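\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[parfill]{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sC}{{\sf C}}
\newcommand{\sK}{{\sf K}}
\newcommand{\sM}{{\sf M}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title{Finite type concordance invariants of string links and homology cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $k$, two string links are related by concordances and $C_k$-moves if and only if no finite type concordance invariant of degree less than $k$ distinguishes them. This concordance form of the Goussarov--Habiro conjecture was known for $k\le 6$. We also prove the corresponding statement for homology cylinders over surfaces with boundary, and we describe the finite type concordance invariants of string links with arbitrary coefficients. The proofs use the clasper calculus of Conant, Schneiderman and Teichner, and their detection of $2$-torsion by Milnor invariants of the next degree, to write the relevant nilpotent groups as ordered products of abelian subgroups.
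\end{abstract}

\maketitle

\section{Introduction}

This paper uses the work of Conant, Schneiderman and Teichner \cite{CST4} on geometric filtrations to settle a question about finite type invariants: are the equivalence relations defined by concordance and clasper surgery detected by invariants of the expected degree? Everything is smooth, and claspers are as in \cite{Hab}. We begin with the objects to be compared.

\begin{itemize}
\item[$\cC$\ :] The concordance group of $m$-component string links in the ball $B=D^2\times I$. A \emph{$C_k$-move} is surgery on a simple tree clasper of degree $k$, that is, with $k-1$ nodes. Such moves and concordances generate the relation of \emph{$C_k$-concordance}. The string links that are $C_k$-concordant to the trivial one form a normal subgroup $\cC_k$, and we put $\sC_k=\cC_k/\cC_{k+1}$. An invariant with values in an abelian group has \emph{degree less than $k$} if its alternating sum over any $k$ disjoint crossing changes vanishes.
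\item[$\cH$\ :] The homology cobordism group of those homology cylinders over a compact connected oriented surface $\Sigma$ which arise from $\Sigma\times I$ by surgery on $Y$-claspers. If $\Sigma$ has one boundary circle, these are the homology cylinders acting trivially on homology. Surgery on tree claspers with $k$ nodes generates \emph{$Y_k$-equivalence}, which gives normal subgroups $\Y_k$ of $\cH$. An invariant has degree less than $k$ if its alternating sum over surgeries on any $k$ disjoint $Y$-claspers vanishes.
\end{itemize}

Goussarov \cite{Gou} and Habiro \cite{Hab} proved that two knots are related by $C_k$-moves exactly when their invariants of degree less than $k$ agree, and they conjectured the same for string links. Meilhan and Yasuhara \cite{MY} verified the conjecture for $k\le5$. They also introduced $C_k$-concordance and proved the concordance form of the conjecture for $k\le 6$. Our main result proves this form in all degrees.

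\begin{thm}\label{thm:main}
For all $m,k\geq 1$, two $m$-component string links are $C_k$-concordant if and only if they agree on every finite type concordance invariant of degree less than $k$.
\end{thm}

\begin{thm}\label{thm:cylinders}
Suppose $\partial\Sigma\neq\emptyset$, and let $k\geq1$. Two elements of $\cH$ are congruent modulo $\Y_k$ if and only if they agree on every finite type homology cobordism invariant of degree less than $k$.
\end{thm}

The original conjecture, in which concordances are not allowed, is not settled here. Theorem~\ref{thm:main} shows that the two string links in any counterexample would have to be $C_k$-concordant. We also do not treat closed surfaces.

Torsion coefficients are essential in both theorems. Habegger and Masbaum \cite{HM} showed that the rational finite type concordance invariants of string links are given by Milnor invariants, and these miss the torsion in $\sC_k$. Massuyeau \cite{Mas} showed that conjectures of this kind are instances of the dimension subgroup problem. That problem has a positive answer when the graded groups are torsion-free, or when $p$th powers multiply the degree by $p$ \cite{Laz}. In general it has a negative answer, by Rips' example \cite{Rips}. Neither positive case applies to $\cC$, whose graded groups contain both free summands and $2$-torsion.

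The torsion in $\sC_d$ occurs for even $d$ and is of two kinds. Classes of the first kind are detected by \emph{higher-order Sato--Levine invariants}. The idea, developed in \cite{CST1} and carried over to claspers in \cite{CST4}, is to evaluate Milnor invariants of degree $d+1$ modulo the values they take on $\cC_{d+1}$. (A related use of the LMO functor appears in \cite{NSS}.) This gives invariants whose apparent degree is one too large. The remaining classes are represented by boundary string links and are measured by \emph{higher-order Arf invariants}, whose values are left undetermined in \cite{CST1,CST4}. The range treated in \cite{MY} ends just before the first of these appears, in degree $6$.

We use the Sato--Levine idea in a different way. It shows that a torsion class of the first kind is a square root of a generator of the next graded group, so that the two together lie in a single cyclic subgroup. For the second kind we prove the following theorem, which makes it unnecessary to know the higher-order Arf invariants.

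\begin{thm}\label{thm:boundary}
Boundary string links with the same Seifert matrix are $C_k$-concordant for every $k$. In particular, the boundary string links form an abelian subgroup $\BB$ of $\cC/\cC_k$.
\end{thm}

The proof iterates an argument of \cite{CST4} which shows that a self-crossing of a clasper doubles its order. Together these two facts yield coordinates in which all finite type concordance invariants can be read off. Polynomial functions on filtered abelian groups are defined in Section~\ref{sec:algebra}.

\begin{thm}\label{thm:coordinates}
For each $k$ there are cyclic subgroups $A_1,\dots,A_r$ of $\cC/\cC_k$ such that multiplication
\[
A:=\BB\times A_1\times\cdots\times A_r\longrightarrow \cC/\cC_k
\]
is a bijection. Filter $A$ by the filtrations induced on its factors. For $d<k$, this bijection identifies the finite type concordance invariants of degree at most $d$ with the polynomial functions of degree at most $d$ on the abelian group $A$.
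\end{thm}

\begin{cor}\label{cor:consequences}
Let $d\geq1$.
\begin{enumerate}
\item The zero-framed closure of a string link $\sigma$ bounds a Whitney tower of order $d$ in $B^4$ if and only if $\sigma$ and the trivial string link agree on all finite type concordance invariants of degree at most $d$.
\item Every homomorphism $\sC_d\to\Q/\Z$ is induced by a finite type concordance invariant of degree at most $d$. This applies in particular to the higher-order Sato--Levine and Arf invariants.
\item For odd $q$, every $\Z/q$-valued concordance invariant of degree at most $d$ is the reduction of an integer-valued one of degree at most $d$.
\end{enumerate}
\end{cor}

Section~\ref{sec:algebra} contains the algebra that turns an ordered product of abelian subgroups into finite type invariants. Section~\ref{sec:boundary} is geometric and proves Theorem~\ref{thm:boundary}. Theorems~\ref{thm:main} and~\ref{thm:coordinates} and Corollary~\ref{cor:consequences} are proven in Section~\ref{sec:string-links}, and Section~\ref{sec:cylinders} deduces Theorem~\ref{thm:cylinders}.

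\section{Filtered groups and finite type invariants}\label{sec:algebra}

A \emph{filtered group} is a group with a finite series $G=G_1\supset G_2\supset\cdots\supset G_k=1$ such that $[G_i,G_j]\subset G_{i+j}$. We write $\gr_dG=G_d/G_{d+1}$, and subgroups always carry the induced filtration. Both $\cC/\cC_k$ and $\cH/\Y_k$ are filtered groups; see \cite[Thm.~5.4]{Hab} and \cite{HabMass}.

For $d\geq 1$, let $\Delta_d(G)$ be the ideal of $\Z[G]$ additively generated by the products
\[
(g_1-1)\cdots(g_s-1),\qquad g_j\in G_{w_j},\quad w_j\geq1,\quad w_1+\dots+w_s\geq d .
\]
A function from $G$ to an abelian group is \emph{polynomial of degree less than $d$} if its linear extension vanishes on $\Delta_d(G)$.

\subsection{Ordered products of abelian subgroups}

\begin{defn}
Abelian subgroups $A_0,\dots,A_r$ of a filtered group $G$ form a \emph{splitting} if the sum map $\bigoplus_i\gr_dA_i\to\gr_dG$ is an isomorphism for every $d$.
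\end{defn}

The next proposition is a Poincar\'e--Birkhoff--Witt statement in the tradition of \cite{Laz}. Its proof uses the cube groups of Host and Kra \cite{HK}.

\begin{prop}\label{prop:splitting}
Let $A_0,\dots,A_r$ be a splitting of $G$, and let $A=\prod_i A_i$, filtered by $A^d=\prod_i(A_i\cap G_d)$. Then the map
\[
\nu\colon A\to G,\qquad \nu(a_0,\dots,a_r)=a_0\cdots a_r,
\]
is a bijection which carries $A^d$ onto $G_d$ and $\Delta_d(A)$ onto $\Delta_d(G)$. In particular, $\nu^{-1}\colon G\to A$ is an injective polynomial function of degree less than $k$.
\end{prop}

\begin{proof}
Recall that $G_d$ is central modulo $G_{d+1}$. Suppose $g\equiv\nu(a)$ modulo $G_d$. By the splitting property there is $b\in A^d$ with $g\equiv\nu(a)\nu(b)\equiv\nu(ab)$ modulo $G_{d+1}$. By induction $\nu$ is onto and $\nu(A^d)=G_d$. If $\nu(a)=\nu(ab)$ with $b\in A^d$, then $\nu(b)\in G_{d+1}$, so $b\in A^{d+1}$. Hence $\nu$ is injective.

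The ideal $\Delta_d(A)$ is spanned by products whose factors come from the individual subgroups $A_i$. Since $A$ is abelian, these factors can be arranged in order of increasing $i$. Therefore $\nu(\Delta_d(A))\subset\Delta_d(G)$.

For the reverse inclusion, fix $g_j\in G_{w_j}$ for $1\le j\le s$, with $\sum w_j\geq d$. For $U\subset\{1,\dots,s\}$ put $w(U)=\sum_{j\in U}w_j$. For $g\in G$, let $g^U$ be the function on subsets $S\subset\{1,\dots,s\}$ whose value is $g$ if $U\subset S$, and $1$ otherwise. For a subgroup $H\subset G$ and $e\geq1$, let $P_e(H)$ be the group generated, under pointwise multiplication, by all
\[
h^U\qquad\text{with}\qquad h\in H\cap G_{\max(e,\,w(U))}.
\]
We have $[g^U,h^V]=[g,h]^{U\cup V}$ and $w(U\cup V)\le w(U)+w(V)$. So each $P_e(G)$ is normal in $P_1(G)$ and central modulo $P_{e+1}(G)$. By the first paragraph, $P_e(G)$ is generated by the subgroups $P_e(A_i)$. As $P_k(G)=1$, the induction of the first paragraph can be repeated and gives
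\[
P_1(G)=P_1(A_0)\,P_1(A_1)\cdots P_1(A_r).
\]

Now take $f=g_1^{\{1\}}\cdots g_s^{\{s\}}\in P_1(G)$, so that
\[
(g_1-1)\cdots(g_s-1)=\sum_S(-1)^{s-|S|}f(S).
\]
The factorization of $P_1(G)$ shows that $\nu^{-1}\circ f=\prod_U a_U^{\,U}$ for some $a_U\in A^{w(U)}$, where $A^0=A$. Thus in $\Z[A]$
\[
\nu^{-1}(f(S))=\prod_{U\subset S}\bigl(1+(a_U-1)\bigr).
\]
Expand this product and take the alternating sum over $S$. The terms that survive are the products $\prod(a_U-1)$ over families of sets $U$ whose union is $\{1,\dots,s\}$. Each has total weight at least $d$. Hence $\nu^{-1}(\Delta_d(G))\subset\Delta_d(A)$.

Finally, the linear extension $\Z[A]\to A$ of the identity sends $a-1$ to $a$, and it kills every product of two or more such factors. So it maps $\Delta_k(A)$ into $A^k=1$.
\end{proof}

\subsection{Polynomial functions are of finite type}

The following fact is due to Habiro \cite[Sec.~6]{Hab}; see also \cite{Mas}. We include the proof of the form that we need.

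\begin{lem}\label{lem:polynomial}
Let $G$ be $\cC/\cC_k$ or $\cH/\Y_k$, and let $d\le k$. The finite type concordance (respectively homology cobordism) invariants of degree less than $d$ are exactly the polynomial functions on $G$ of degree less than $d$.
\end{lem}

\begin{proof}
For disjoint simple tree claspers $T_1,\dots,T_r$ on a string link $\sigma$, let $[\sigma;T_1,\dots,T_r]$ be the alternating sum of the surgeries on all subcollections. If the degrees of the $T_i$ add up to at least $d$, then every invariant of degree less than $d$ vanishes on this bracket \cite[Sec.~6]{Hab}. So such an invariant factors through $G$ and is polynomial of degree less than $d$.

Conversely, we show that such a bracket lies in $\Delta_d(G)$. Taking $d$ claspers of degree one then completes the proof for string links. We use induction on $r$, and for fixed $r$ downward induction on the total degree. The latter can start because the bracket vanishes in $\Z[G]$ once some $T_i$ has degree at least $k$.

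If the $T_i$ lie in separate layers stacked on top of $\sigma$, then the bracket is $\sigma\prod_i(1_{T_i}-1)\in\Delta_d(G)$. Let $d_i$ be the degree of $T_i$. This layered position can be reached by two kinds of moves, whose effects are computed in \cite[Sec.~4]{Hab}.
\begin{enumerate}
\item An edge of $T_i$ passes through a strand. This changes surgery on $T_i$ by $C_{d_i+1}$-moves supported near $T_i$. So the bracket changes by brackets with $r$ entries and larger total degree.
\item For $i\ne j$, an edge of $T_i$ passes through an edge of $T_j$, or a leaf of $T_i$ slides past a leaf of $T_j$. Only the terms containing both claspers are affected, and they change by $C_{d_i+d_j}$-moves supported near $T_i\cup T_j$. So the bracket changes by brackets with $r-1$ entries and total degree at least $d$.
\end{enumerate}
All of these error terms lie in $\Delta_d(G)$ by induction.

For homology cylinders, degree means the number of nodes. Write the underlying manifold as surgery on a union $C$ of $Y$-claspers in $\Sigma\times I$. The $T_i$ can be moved to separate layers above $C$ by passing them through $C$ and through each other. By \cite[Lem.~14]{CST4}, these two operations have the effects described in (1) and (2).
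\end{proof}

\section{Boundary string links and claspers with null leaves}\label{sec:boundary}

\subsection{Clasper conventions}\label{subsec:conventions}

A \emph{rooted clasper} for $\sigma$ is a tree clasper in $B\setminus\sigma$ with at least one node and a distinguished leaf, the \emph{root}. The root is a meridian of $\sigma$, and it bounds a small disk whose interior misses all claspers. The other leaves are arbitrary framed knots. Surgery on a rooted clasper $T$ produces a string link $\sigma_T$ in $B$. We will use the following standard facts.

\begin{itemize}
\item[(Z)] \emph{The zip construction} \cite[Sec.~4.2]{CT1}. Cutting a leaf of $T$ into two loops replaces $T$ by two disjoint claspers of the same shape. One is $T$ with the first loop as its leaf. The other has the second loop as a leaf, and its remaining leaves are parallel to those of $T$. Its edges lie in a regular neighborhood of the first clasper and avoid any caps.
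\item[(H)] Two leaves that form a Hopf link in an otherwise empty ball can be replaced by an edge, and conversely \cite{Hab}.
\item[(S)] Suppose a leaf of $T$ bounds an embedded surface which induces its framing and misses $\sigma$, the root disk and the rest of $T$. Let $u_i,v_i$ be a symplectic basis of curves on the surface. Then $T$ can be replaced by disjoint rooted claspers $T_i$, each with one more node than $T$. The leaves of $T_i$ are parallel to $u_i$, to $v_i$ and to the other leaves of $T$ \cite{CT1}.
\item[(W)] $C_{n+1}$-concordance coincides with order $n$ Whitney tower concordance \cite{CST5}.
\item[(G)] Surgery on a rooted clasper with $n$ nodes is a grope cobordism of class $n+1$ \cite{CT1}. Hence it is an order $n$ Whitney tower concordance \cite{S}, and so a $C_{n+1}$-concordance.
\end{itemize}

Fact (W) was announced for string links in \cite{CST4}, and the argument is the same as for links. After a tower is split, its singularities lie in $4$-balls whose boundaries meet the concordance in iterated Bing doubles of the Hopf link. Moving these balls to one end of the concordance turns them into tree clasper surgeries.

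The next lemma is a rooted version of \cite[Lem.~13]{CST4}, which goes back to Levine \cite{Lev}; compare also \cite{CT2}. The root ensures that we get a concordance in $B\times I$, and not only in a homology cobordism.

\begin{lem}\label{lem:concordance}
Let $T$ be a rooted clasper with a leaf $\mu$ that bounds an embedded disk in $B\setminus\sigma$, compatible with its framing. The disk may intersect $T$. Then $\sigma_T$ is concordant to $\sigma$.
\end{lem}

\begin{proof}
Apply (H) to the edge at $\mu$. Then surgery on $T$ becomes surgery on $\mu$, on a meridian $c_0$ of $\mu$, and on a clasper $T'$ which contains the root and has a leaf encircling $c_0$. Surgery on $T'$, viewed from that leaf, preserves $(B,\sigma,\mu)$ and changes $c_0$ into a curve $c$. So $\sigma_T$ is obtained by surgery on $\mu\cup c$.

Starting from $B\times I$, regard the zero-framed unknot $\mu$ as a dotted circle and attach a $2$-handle along $c$. Since the disk misses $\sigma$, the resulting cobordism contains $\sigma\times I$, which runs from $\sigma$ to $\sigma_T$. If $\sigma$ is forgotten, the root of $T'$ is a trivial leaf, and so $(B,\mu,c)\cong(B,\mu,c_0)$. Thus the two handles cancel and the cobordism is a product.
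\end{proof}

\subsection{Null leaves}

A \emph{marking} of $\sigma$ is a homomorphism $\phi$ from $\pi=\pi_1(B\setminus\sigma)$ to a free group which is injective on first homology. The image of $\phi$ is free, so the five-term exact sequence shows that $N=\Ker\phi$ satisfies
\begin{equation}\label{eq:perfect}
N=[N,\pi].
\end{equation}
Call a leaf \emph{null} if it represents an element of $N$ and its framing in $B$ is even. Call a rooted clasper \emph{good} if it has at least two null leaves. A root is never null.

\begin{lem}\label{lem:marking}
If $T$ is good, then $\phi$ induces a marking of $\sigma_T$, and good claspers disjoint from $T$ remain good.
\end{lem}

\begin{proof}
Let $X$ be the complement of $\sigma$ and a regular neighborhood of $T$. The group $\pi$ is obtained from $\pi_1X$ by killing the meridians of the leaves. The group of $\sigma_T$ is obtained instead by equating the meridian of each leaf with an iterated commutator. In this commutator, every other leaf appears as an entry, up to conjugation and inversion. (Apply the Borromean relation at each node, as in the proof of \cite[Lem.~30]{CST4}.)

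Since there are two null leaves, each of these commutators has an entry killed by $\phi$. So the restriction of $\phi$ to $\pi_1X$ respects the new relations. The meridians of the strands have the same images as before, so we get a marking. Framings of other leaves do not change, because clasper surgery preserves linking numbers.
\end{proof}

\begin{prop}\label{prop:null}
If $T$ is a good clasper for a marked string link $\sigma$, then $\sigma_T$ is $C_k$-concordant to $\sigma$ for every $k$.
\end{prop}

\begin{proof}
Fix $k$, and write $\equiv$ for $C_k$-concordance. We use downward induction on the number $n$ of nodes of $T$, for all marked string links at once. For large $n$ the claim follows from (G). By the inductive hypothesis and Lemma~\ref{lem:marking}, any clasper with more than $n$ nodes may be erased from a disjoint collection of good claspers.

\emph{Step 1. Let $T$ and $T'$ be disjoint good claspers with $n$ nodes. Passing a non-root leaf $\ell$ of $T$ through a non-root leaf $\ell'$ of $T'$ preserves $\sigma_{T\cup T'}$ up to $\equiv$.}

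The move replaces $\ell$ by its band sum with a small meridian $\mu$ of $\ell'$. By (Z) we recover $T$, together with a clasper $T_1$ having $\mu$ as a leaf. The disk bounded by $\mu$ meets only $\ell'$.

Now regard $\ell'$ as the band sum of a loop that misses this disk and a small meridian $\mu'$ of $\mu$. By (Z) we recover $T'$, together with a clasper $T_2$ having $\mu'$ as a leaf. The edges of $T_2$ stay near $T'$, which now misses the disk of $\mu$. So $\mu$ and $\mu'$ form a Hopf link in an otherwise empty ball.

By (H), the claspers $T_1$ and $T_2$ merge into a rooted clasper $T_3$ with $2n$ nodes. It has parallel copies of all leaves of $T$ and $T'$ other than $\ell$ and $\ell'$. In particular it inherits a null leaf from each of them. So $T_3$ is good and may be erased.

\emph{Step 2. Let $T$ be good with $n$ nodes. A crossing change between non-root leaves $\ell$ and $\ell'$ of $T$, possibly with $\ell=\ell'$, preserves $\sigma_T$ up to $\equiv$.}

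We follow the proof of \cite[Lem.~15]{CST4}. Realize the crossing change by a clasper $E$ with a single edge, whose leaves are meridians of $\ell$ and $\ell'$. Use (Z) to cut off from $\ell$ the small loop that links $E$, and then perform surgery on $E$. The result is the original $T$ together with a clasper $T_1$.

The leaves of $T_1$ are copies of the leaves of $T$ other than $\ell$, and one new leaf $\mu$. This new leaf bounds a framed disk which misses $\sigma$, meets $\ell'$ once, and otherwise meets only $T_1$. Both $\mu$ and the copy of a null leaf other than $\ell$ are null, so $T_1$ is good.

By Step 1 we may pull $\mu$ off $\ell'$. Its disk then lies in the complement of $\sigma_T$, and Lemma~\ref{lem:concordance} removes $T_1$.

\emph{Step 3. Raising the number of nodes.}

Isotope the edges and nodes of $T$ into a small ball around the root disk, and let $\ell$ be a null leaf. By \eqref{eq:perfect}, $\ell$ represents a product $\prod_i[u_i,v_i]$ with $u_i\in N$. Thicken a generic wedge of circles representing the $u_i$ and $v_i$ to an embedded surface $S$, based at the attaching point of $\ell$ and missing the rest of $T$. Twist its bands so that each $u_i$ is evenly framed.

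The loops $\ell$ and $\partial S$ are homotopic in $B\setminus\sigma$, and both have even framing. A self-crossing change at a small kink alters a framing by $\pm2$. Hence $\ell$ can be moved to $\partial S$, with its surface framing, by isotopies and crossing changes. The homotopy can be kept off the small ball, so only crossings between non-root leaves occur. The clasper stays good throughout, and by Step 2 the class of $\sigma_T$ is unchanged.

Finally, apply (S) to $S$. Each resulting clasper has $n+1$ nodes and two null leaves, namely $u_i$ and a copy of a second null leaf of $T$. All of them may be erased, so $\sigma_T\equiv\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:boundary}}

Recall that $\sigma$ is a \emph{boundary string link} if its components, closed up by standard arcs in $\partial B$, bound disjoint surfaces $F_1,\dots,F_m$ in $B$. A Seifert matrix records the linking numbers $\operatorname{lk}(x^+,y)$ on symplectic bases of the groups $H_1(F_i)$. Counting intersections with the $F_i$ gives a marking of $\sigma$ which kills every loop disjoint from the surfaces.

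We first reduce to moves on bands, as Naik and Stanford \cite{NS} did for knots; see \cite{GK} for boundary links. After an isotopy, each $F_i$ is a standard strip along its closing arc, with bands attached whose cores represent the chosen basis. The bands form a framed tangle in a ball. The Seifert matrix determines the linking numbers and framings of this tangle. So if two boundary string links have the same Seifert matrix, then their band tangles are related by delta moves \cite{MN,NS}.

Each delta move is surgery on a $Y$-clasper whose leaves are zero-framed meridians of bands, and its result is again a boundary string link. All three leaves miss the surfaces, so they are null. Use (Z) to cut one of them into two meridians of $\sigma$. This gives two rooted claspers, both good. By Lemma~\ref{lem:marking} and Proposition~\ref{prop:null}, the delta move preserves the $C_k$-concordance class. This proves the first statement.

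Products and concordance inverses of boundary string links are boundary string links. If $\sigma$ and $\tau$ have Seifert matrices $V$ and $V'$, then both $\sigma\tau$ and $\tau\sigma$ have Seifert matrix $V\oplus V'$ in suitable bases. So $\sigma$ and $\tau$ commute in $\cC/\cC_k$. \hfill$\square$

\section{Splitting the string link concordance group}\label{sec:string-links}

\subsection{The graded groups}

Consider the string links whose Milnor invariants of length at most $d$ vanish. On this subgroup of $\cC$, the Milnor invariants of length $d+1$ give a homomorphism $\mu_d$ onto a finitely generated free abelian group $\sM_d$ \cite{HL}. This is the group ${\sf D}_{d-1}$ of \cite{CST4}, apart from framings when $d=1$. The map $\mu_d$ is defined on $\cC_d$ and vanishes on $\cC_{d+1}$.

By (W), for $d\geq2$ the group $\sC_d$ is the graded group of order $d-1$ of the Whitney tower filtration on string links. By \cite[Thm.~1]{CST4} this agrees with the corresponding group for links. We can therefore state the classification from \cite{CST1,CST2,CST3} as follows. For the boundary string links in (2), see \cite[Lem.~12]{CST2} and \cite[Thm.~2, Cor.~3]{CST4}.

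\begin{thm}[Conant, Schneiderman and Teichner]\label{thm:CST}\
\begin{enumerate}
\item For odd $d$, the map $\mu_d\colon\sC_d\to\sM_d$ is injective and its cokernel is annihilated by $2$. For $d=1$ it is the isomorphism given by linking numbers.
\item For even $d$, the kernel $\sK_d$ of $\mu_d\colon\sC_d\to\sM_d$ is a finite group annihilated by $2$. The invariant $\mu_{d+1}$ induces an epimorphism
\[
\SL_d\colon \sK_d\longrightarrow \sM_{d+1}/\mu_{d+1}(\cC_{d+1}),
\]
whose kernel is generated by classes of boundary string links lying in $\cC_d$.
\end{enumerate}
\end{thm}

We now choose generators, treating each even $d$ together with $d+1$. By (1) there is a basis $e_1,\dots,e_t$ of $\sM_{d+1}$ such that
\[
2e_1,\ \dots,\ 2e_s,\ e_{s+1},\ \dots,\ e_t
\]
is a basis of $\mu_{d+1}(\cC_{d+1})$. Choose
\begin{itemize}
\item $x_1,\dots,x_s\in\cC_d$ with $\mu_d(x_i)=0$ and $\mu_{d+1}(x_i)=e_i$;
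\item $y_{s+1},\dots,y_t\in\cC_{d+1}$ with $\mu_{d+1}(y_i)=e_i$;
\item elements $z_j\in\cC_d$ whose images under $\mu_d$ form a basis of $\mu_d(\cC_d)$.
\end{itemize}
To find $x_i$, use the surjectivity of $\SL_d$ and then correct by an element of $\cC_{d+1}$. In degree $1$, choose string links representing a basis of $\sC_1$.

\begin{prop}\label{prop:basis}
Let $G=\cC/\cC_k$. The subgroup $\BB$ and the cyclic subgroups generated by the chosen string links of degree less than $k$ form a splitting of $G$.
\end{prop}

\begin{proof}
The subgroup $\BB$ is abelian by Theorem~\ref{thm:boundary}. Milnor invariants vanish on boundary string links. So Theorem~\ref{thm:CST} shows that, for $d<k$, the group $\gr_d\BB$ is zero if $d$ is odd and equals $\Ker\SL_d$ if $d$ is even.

The generators of degree $1$, the $y_i$ and the $z_j$ have infinite order in the graded group where they first appear. Each of their cyclic subgroups therefore contributes a single copy of $\Z$, in that degree.

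The class of $x_i$ in $\sC_d$ has order two, because it lies in $\sK_d$ and $\SL_d(x_i)\neq0$. So $x_i^2\in\cC_{d+1}$, and $\mu_{d+1}(x_i^2)=2e_i$. Thus $\langle x_i\rangle$ contributes $\Z/2$ in degree $d$. If $d+1<k$, it also contributes a copy of $\Z$ in degree $d+1$, generated by $x_i^2$. It contributes nothing else.

The elements $\SL_d(x_i)$ form a basis of the target of $\SL_d$ over $\Z/2$. Hence
\begin{align*}
\sC_d&=\Ker\SL_d\ \oplus\ \bigoplus_{i\le s}(\Z/2)[x_i]\ \oplus\ \bigoplus_j\Z[z_j],\\
\sC_{d+1}&=\bigoplus_{i\le s}\Z[x_i^2]\ \oplus\ \bigoplus_{i>s}\Z[y_i],
\end{align*}
where the second line uses the injectivity of $\mu_{d+1}$. These decompositions, and the basis of $\sC_1$, are what a splitting requires.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:coordinates}}

Theorem~\ref{thm:coordinates} follows by applying Proposition~\ref{prop:splitting} to the splitting of Proposition~\ref{prop:basis}, and then using Lemma~\ref{lem:polynomial}.

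By Lemma~\ref{lem:polynomial}, concordance invariants of degree less than $k$ factor through $\cC/\cC_k$. This is one direction of Theorem~\ref{thm:main}. Conversely, the composition
\[
\cC\longrightarrow\cC/\cC_k\overset{\nu^{-1}}{\longrightarrow}A
\]
is a concordance invariant of degree less than $k$, by Proposition~\ref{prop:splitting} and Lemma~\ref{lem:polynomial}. It separates $C_k$-concordance classes because $\nu^{-1}$ is injective. \hfill$\square$

\subsection{Proof of Corollary~\ref{cor:consequences}}

Take $k=d+1$. Statement (1) is Theorem~\ref{thm:main} combined with (W).

For (2), note that $\nu$ restricts to a group isomorphism $A^d\to\sC_d$, since $\sC_d$ is central in $\cC/\cC_{d+1}$. A homomorphism $A^d\to\Q/\Z$ extends to $A$. Compose such an extension with $\nu^{-1}$.

For (3), consider the ring $R=\Z[\frac12]\otimes\Z[A]/\Delta_{d+1}(A)$. Its augmentation ideal is nilpotent. So for every $a\in A$ the element $a+1$ is a unit, and
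\[
a-1=(a+1)^{-1}(a^2-1).
\]
It follows that elements of $2$-power order become trivial in $R$. This disposes of the finite $2$-group $\BB$ and of the finite cyclic factors. It also follows that each remaining $x_i-1$ has the same weight as $x_i^2-1$.

Therefore $R$ is a polynomial ring over $\Z[\frac12]$ on weighted variables, modulo the monomials of weight greater than $d$. In particular $R$ is torsion-free. So the finitely generated abelian group $\Z[A]/\Delta_{d+1}(A)$ has no odd torsion, and every homomorphism from it to $\Z/q$ lifts to $\Z$. \hfill$\square$

\section{From string links to homology cylinders}\label{sec:cylinders}

\subsection{Reduction to planar surfaces}

Since $\partial\Sigma\ne\emptyset$, the product $\Sigma\times I$ is a handlebody, of genus $m$ say. It is diffeomorphic to $\Sigma_{0,m+1}\times I$, where $\Sigma_{0,m+1}$ is a disk with $m$ holes. Reparametrizing boundaries gives Habegger's bijection between the corresponding sets $\cH$; see \cite{H} and \cite[Sec.~4]{CST4}. This bijection need not be a homomorphism. However, it respects homology cobordism, $Y_k$-equivalence and the degree of invariants, since none of these involves the product. So it suffices to treat $\Sigma=\Sigma_{0,m+1}$.

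We may also assume that $m$ is even. Indeed, adding a trivial strand and deleting it again are operations that respect the same three notions.

Taking exteriors of zero-framed string links gives a homomorphism $\mathrm{C}\colon\cC_2\to\cH$. It preserves Milnor invariants and maps $\cC_{d+1}$ into $\Y_d$. We need the following facts from \cite[Thm.~4 and Sec.~4]{CST4}.
\begin{itemize}
\item Milnor invariants of length at most $d+1$ vanish on $\Y_d$.
\item The induced map $\sC_{d+1}\to\Y_d/\Y_{d+1}$ is onto for $d\geq2$.
\item The group $\Y_1/\Y_2$ is generated by the image of $\sC_2$ and the class of $P$, the connected sum of $\Sigma\times I$ with the Poincar\'e sphere.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:cylinders}}

Let $G=\cH/\Y_k$, and let $A_0\subset G$ be generated by $P$ and the exteriors of boundary string links. The element $P$ is central, so $A_0$ is abelian by Theorem~\ref{thm:boundary}. All Milnor invariants vanish on $A_0$.

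We claim that $A_0$ and the cyclic subgroups generated by the $\mathrm{C}(x_i)$, $\mathrm{C}(y_i)$ and $\mathrm{C}(z_j)$ form a splitting of $G$. Here we use the generators of Section~\ref{sec:string-links} whose degree is between $2$ and $k$.

The facts above give $\mu_{d+2}(\Y_{d+1})=\mu_{d+2}(\cC_{d+2})$ for all $d\geq1$. Hence $\mu_{d+1}$ is defined on $\Y_d/\Y_{d+1}$, and for odd $d$ the map $\SL_{d+1}$ is defined on its kernel. Both maps are compatible with $\mathrm{C}$, and both vanish on $\gr_dA_0$.

These invariants show that each of the chosen cyclic subgroups has the same graded groups as in Proposition~\ref{prop:basis}, with degrees lowered by one. They also show that the sum of these graded groups and $\gr_dA_0$ is direct. The sum is all of $\gr_dG$, because it contains the image of $\sC_{d+1}$ and, for $d=1$, the class of $P$. This proves the claim.

By Proposition~\ref{prop:splitting} and Lemma~\ref{lem:polynomial}, the map $\nu^{-1}$ is a homology cobordism invariant of degree less than $k$ which is injective on $\cH/\Y_k$. Conversely, Lemma~\ref{lem:polynomial} shows that every such invariant factors through $\cH/\Y_k$. \hfill$\square$

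\end{document}
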